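\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\PPP}{{\mathbb P}}
\newcommand{\conv}{\operatorname{conv}}

\begin{document}
\title{Convex Bodies of Maximal Symmetric Hull in Dimension Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a convex body $K\subset\RR^n$, let $\EE(K)$ be the least volume of a centrally symmetric convex body containing $K$, divided by the volume of $K$. F\'ary and R\'edei conjectured in 1950 that simplices maximize $\EE$. We prove this conjecture in dimension three: every convex body $K\subset\RR^3$ satisfies $\EE(K)\le 3$, with equality only for tetrahedra. We also obtain a stability estimate. The proof uses a first order condition at a polytope which is extremal among polytopes with a bounded number of facets.
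\end{abstract}
\maketitle

\section{Introduction}

We work in $\RR^n$ with its scalar product $\langle\cdot,\cdot\rangle$ and unit sphere $S^{n-1}$. Compact convex sets with interior points are called {\it convex bodies}. The volume of a convex body $K$ is $|K|$, its support function is $h_K$, its face with outer normal $u$ is $F(K,u)$, and $\conv(A,B)$ stands for the convex hull of $A\cup B$. Standard facts on polytopes and mixed volumes can be found in \cite{Sc}.

The smallest convex set which contains $K$ and is symmetric about a point $x$ is $\conv(K,2x-K)$. We set
$$
f_K(x)=|\conv(K,2x-K)|\qquad\mbox{and}\qquad \EE(K)=\min_{x\in\RR^n}\frac{f_K(x)}{|K|}.
$$
Thus $\EE(K)$ is the relative volume of a smallest {\it symmetric hull} of $K$. It is an affine invariant, and its reciprocal is known as the Estermann measure of symmetry (see \cite{Gr}).

F\'ary and R\'edei \cite{FR} computed $\EE$ for a simplex $\Delta^n$. Their conjecture (see also \cite{AEFO}) is that every convex body $K\subset\RR^n$ satisfies
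\begin{equation}\label{eq:FR}
\EE(K)\le\EE(\Delta^n)=\binom{n}{\lfloor n/2\rfloor}.
\end{equation}
For $n=2$ this is a theorem of Estermann \cite{E}; other proofs are in \cite{F,L}. In every dimension, Rogers and Shephard \cite{RS} proved that $f_K(x)\le 2^n|K|$ for all $x\in K$. Artstein-Avidan, Einhorn, Florentin and Ostrover \cite{AEFO} placed (\ref{eq:FR}) in a family of conjectures which implies Godbersen's conjecture on the mixed volumes of $K$ and $-K$, and they proved this family in the plane. Godbersen's conjecture was recently proved by Kotrbat\'y and Mouamine \cite{KM}, and higher order versions of both problems are discussed in \cite{FK}. To our knowledge, (\ref{eq:FR}) has remained open for every $n\ge3$.

Our purpose is to settle the case $n=3$. In Theorem \ref{th:main} we prove that
$$
\EE(K)\le 3\quad\mbox{for every convex body } K\subset\RR^3,
$$
with equality only for tetrahedra, and that a body close to equality fills almost all of a circumscribed tetrahedron.

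Section \ref{sec:tools} collects the tools: a formula for $f_K$ in terms of mixed area measures, a decomposition of these measures along edges, and an estimate for polytopes of large Minkowski asymmetry. In Section \ref{sec:prop} we consider an extremal polytope with at most $m$ facets, and in Theorem \ref{th:first} we derive a first order inequality by moving its facets outwards. Parallel displacement of facets goes back to Lindel\"of and Minkowski. The technique of combining first order inequalities at an extremal polytope with global volume identities appears, for the volume product and a bounded number of vertices, in \cite[Section 3]{AFZ}.

In Section \ref{sec:max} we choose the speeds of the facets and show that the first order inequality rules out a counterexample.

\section{Main tools}\label{sec:tools}

From now on $n=3$. For a function $f$ and a finitely supported signed measure $\mu$ on $S^2$ we write
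$$
[f,\mu]=\frac13\int f\,d\mu,\qquad \check f(u)=f(-u),\qquad f_+=\max(f,0).
$$
The mixed area measure $S(K,L)$ of two polytopes gives to each $u\in S^2$ a mass equal to the planar mixed area of $F(K,u)$ and $F(L,u)$. It annihilates linear functions. The mixed volume $V(K,L,M)=[h_M,S(K,L)]$ is symmetric, monotone and Minkowski linear in each argument \cite[Section 5.1]{Sc}. We extend $S$ and $V$ by linearity to differences of support functions of polytopes.

When $K$ is fixed, we put
$$
h_x=h_{K-x},\qquad w=h_x+\check h_x,\qquad \delta_x=h_x-\check h_x=2h_x-w .
$$
The width $w$ does not depend on $x$. The {\it Minkowski asymmetry} $s=s(K)$ is the least number such that $z-K\subset s(K-z)$ for some point $z$, which is called a {\it Minkowski center}. Such a point satisfies
\begin{equation}\label{eq:mink}
w\le (s+1)h_z\le sw .
\end{equation}
We shall look for the center of the symmetric hull in the set
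$$
\Omega(K)=\{x:\ x-K\subset 3(K-x)\}=\{x:\ w\le 4h_x\le 3w\}.
$$
By the theorem of Minkowski and Radon (see \cite{Gr}), $\Omega(K)$ contains the centroid of $K$. So $s\le 3$ and $z\in\Omega(K)$. Moreover $s=3$ only for tetrahedra, and for them $\Omega(K)$ is a single point.

In the rest of this section $K$ is a polytope. We set
$$
S_0=S(K,K),\quad S_1=S(K,-K),\quad S_2=S(-K,-K),\quad \Sigma_K=S_0+S_1+S_2,
$$
and $v=V(K,K,-K)$. The measure $S_2$ is the reflection of $S_0$, the measures $S_1$ and $\Sigma_K$ are even, and for every $x$
\begin{equation}\label{eq:basic}
[h_x,S_0]=|K|,\qquad [\check h_x,S_0]=[h_x,S_1]=[\check h_x,S_1]=v .
\end{equation}

\begin{lemma}\label{lem:volume}
For every $x$ one has $f_K(x)=|K|+[(\delta_x)_+,\Sigma_K]$. At a Minkowski center,
\begin{equation}\label{eq:crude}
\frac{f_K(z)}{|K|}\le 1+\frac{(s-1)(2s+1)}{s+1}.
\end{equation}
\end{lemma}

\begin{proof}
We may take $x=0$. Let $D=\conv(K,-K)$, so that $h_D-h_{-K}=(\delta_0)_+$. By multilinearity,
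$$
|D|-|K|=[(\delta_0)_+,\,S(D,D)+S(D,-K)+S(-K,-K)].
$$
Where $\delta_0>0$ we have $F(D,u)=F(K,u)$, so there the measure on the right coincides with $\Sigma_K$. This proves the formula.

Since $\delta_z$ is odd, $[(\delta_z)_+,\Sigma_K]=\frac12[|\delta_z|,\Sigma_K]$. Now (\ref{eq:crude}) follows from $|\delta_z|\le\frac{s-1}{s+1}w$, from $[w,\Sigma_K]=2|K|+4v$, and from $v\le s|K|$.
\end{proof}

Let $U$ be the set of outer unit normals of the facets of $K$. The outer unit normals along an edge $e$ form a closed arc $\Gamma_e$ with endpoints in $U$. We denote by $\Gamma$ the union of these arcs. Every measure $S(K,L)$ is concentrated on $\Gamma$.

\begin{lemma}\label{lem:edges}
Let $f\ge0$ be a difference of support functions of polytopes. Then $S(K,f)=\sum_e\sigma_e$, where $\sigma_e$ is a signed measure on $\Gamma_e$ with the following properties.
\begin{itemize}
\item[(i)] If $f$ vanishes at an endpoint $u$ of $\Gamma_e$, then $\sigma_e(\{u\})\ge0$, with equality if $f$ vanishes near $u$.
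\item[(ii)] If $f$ vanishes at both endpoints, then $\sigma_e$ annihilates linear functions.
\end{itemize}
\end{lemma}

\begin{proof}
Parametrize $\Gamma_e$ by arc length $t\in[0,T]$. Let $\sigma_e$ be half the length of $e$ times the measure which has mass $f'(0+)$ at $0$, mass $-f'(T-)$ at $T$, and mass $f'(t+)-f'(t-)$ at each interior point $t$.

The directional derivative of $h_L$ at $u$ is the support function of $F(L,u)$. The mixed area of a polygon or segment $P$ with $Q$ is half the sum, over the sides of $P$, of the length of the side times the value of $h_Q$ at its outer normal (a segment has two sides). Finally, the arc $\Gamma_e$ leaves an endpoint $u$ in the direction of the outer normal of the polygon $F(K,u)$ at its side $e$. These three facts give $S(K,f)=\sum_e\sigma_e$.

Property (i) holds because $f\ge0$. For (ii), let $l$ be linear. The Wronskian $f'l-fl'$ is constant between the break points of $f$. Hence the sum of $l(t)(f'(t+)-f'(t-))$ over the interior points equals $f'(T-)l(T)-f'(0+)l(0)$, which cancels the contribution of the endpoints.
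\end{proof}

\begin{lemma}\label{lem:move}
Let $\psi:U\to[0,\infty)$ and
$$
K_\varepsilon=\{x:\ \langle x,u\rangle\le h_K(u)+\varepsilon\psi(u)\ \mbox{ for all } u\in U\}.
$$
Then $\psi$ extends to a nonnegative function on $S^2$, linear on each $\Gamma_e$, such that $h_{K_\varepsilon}=h_K+\varepsilon\psi$ for all small $\varepsilon\ge0$.
\end{lemma}

\begin{proof}
The common point of three of the displaced planes, with independent normals, is an affine function of $\varepsilon$. For small $\varepsilon>0$, its position relative to each of the other planes does not depend on $\varepsilon$. So the normal fan of $K_\varepsilon$ is constant and $h_{K_\varepsilon}$ is affine in $\varepsilon$. Since $K_\varepsilon$ decreases to $K$, we get $h_{K_\varepsilon}=h_K+\varepsilon\tilde\psi$ for some function $\tilde\psi\ge0$.

A relative interior point of an edge $e$ lies in exactly two facet planes, with normals $u_1,u_2$. Therefore, for small $\varepsilon$, some point of $K_\varepsilon$ lies on both displaced planes. It follows that $\tilde\psi(c_1u_1+c_2u_2)=c_1\psi(u_1)+c_2\psi(u_2)$ for $c_1,c_2\ge0$.
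\end{proof}

The next proposition is a variant of the stability estimates for the Minkowski asymmetry in \cite{B,Sc2}. We prove the form that we need.

\begin{prop}\label{prop:asym}
Assume that $s>2$. Then there is a tetrahedron $\Delta\supset K$ such that
\begin{equation}\label{eq:v}
v\ge 3(s-2)|\Delta|.
\end{equation}
Moreover, for all $x\in\Omega(K)$ and $u\in S^2$,
\begin{equation}\label{eq:close}
|\langle x-z,u\rangle|\le\frac{3-s}{4(s-2)}\,w(u).
\end{equation}
\end{prop}

\begin{proof}
The point $z$ maximizes $\min_{u\in U}h_x(u)/w(u)$, and the maximum is $1/(s+1)$. Hence $0=\sum\pi_iu_i/w(u_i)$ for some $u_i\in U$ attaining the minimum at $z$ and some $\pi_i>0$ with sum $1$. Choose such a family with as few elements as possible; it has at most four. The affine functions
$$
\lambda_i(x)=(s+1)\pi_i\,h_x(u_i)/w(u_i)
$$
are nonnegative on $K$ and have sum $1$. So $H_i=\max_K\lambda_i=(s+1)\pi_i$ is at most $1$. As $\sum H_i=s+1>3$, there are exactly four indices. By minimality, the $\lambda_i$ are the barycentric coordinates of a tetrahedron $\Delta\supset K$. Put $\eta=3-s=\sum(1-H_i)$ and choose $a_i\in K$ with $\lambda_i(a_i)=H_i$.

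The matrix $(\lambda_i(a_j))$ is stochastic, with trace $4-\eta$. Its eigenvalues $\zeta_k$ thus satisfy $|\zeta_k|\le1$ and $\sum(1-|\zeta_k|)\le\eta$, whence $\prod|\zeta_k|\ge1-\eta$. So the tetrahedron $T\subset K$ with vertices $a_i$ has volume at least $(s-2)|\Delta|$. Since $v\ge V(T,T,-T)=3|T|$, we obtain (\ref{eq:v}).

Let $W$ be the width of $\Delta$ in the direction $u$, attained between its $i$-th and $j$-th vertices. Comparing these vertices with $a_i$ and $a_j$ gives
$$
w(u)\ge\big(1-(1-H_i)-(1-H_j)\big)W\ge(s-2)W .
$$
Every point of $\Omega(K)$ satisfies $\lambda_k\ge H_k/4$ for all $k$, and these inequalities define a translate of $\frac{\eta}{4}\Delta$. This gives (\ref{eq:close}).
\end{proof}

\section{Properties of Polytopes of Maximal Symmetric Hull}\label{sec:prop}

\begin{definition}
For a convex body $K\subset\RR^3$ we set
$$
\Phi(K)=\min_{x\in\Omega(K)}\frac{f_K(x)}{|K|},\qquad
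\theta(K)=1-\max_{\Delta\supset K}\frac{|K|}{|\Delta|},\qquad
\Psi(K)=\Phi(K)+\frac{\theta(K)^2}{100},
$$
where $\Delta$ ranges over tetrahedra. A point at which the minimum defining $\Phi(K)$ is attained is called an optimal center. For $m\ge4$, we denote by $\PPP_m$ the set of three-dimensional polytopes with at most $m$ facets.
\end{definition}

These functionals are affine invariant, and $\EE\le\Phi$. Also $0\le\theta<1$, and $\theta$ vanishes exactly on tetrahedra. For a regular tetrahedron, the convex function $f_K$ is invariant under the symmetries of $K$, so it is minimal at the centroid, where the hull is a cube of volume $3|K|$. Thus $\EE=\Phi=\Psi=3$ for every tetrahedron.

\begin{lemma}\label{lem:attained}
The functionals $\Phi$ and $\Psi$ are continuous for the Hausdorff distance, and $\Psi$ attains its maximum on $\PPP_m$.
\end{lemma}

\begin{proof}
The functional $\theta$ is continuous, and $f_K(x)$ is jointly continuous in $K$ and $x$. Let $K_j\to K$. Limits of points of $\Omega(K_j)$ belong to $\Omega(K)$, so $\Phi(K)\le\liminf\Phi(K_j)$.

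For the converse, suppose first that $s(K)<3$. Then the points $x$ with $4h_x>w$ on $S^2$ are dense in $\Omega(K)$, because $z$ is such a point. Each of them lies in $\Omega(K_j)$ for large $j$. If $s(K)=3$, the centroids of the $K_j$ converge to the only point of $\Omega(K)$. In both cases $\limsup\Phi(K_j)\le\Phi(K)$.

By John's theorem, it is enough to maximize $\Psi$ over the members of $\PPP_m$ lying between the unit ball and its threefold dilate. They form a compact set.
\end{proof}

The function $f_K$ need not be differentiable at an optimal center. We replace it by an affine minorant.

\begin{lemma}\label{lem:mult}
Let $K$ be a polytope with $|K|=1$, and let $R=\Phi(K)$. There are a function $p$ on the support of $\Sigma_K$, with $0\le p\le1$ and $p+\check p=1$, and numbers $m_u\ge0$, $u\in U$, such that for all $x\in\RR^3$
\begin{equation}\label{eq:ell}
\ell(x):=1+[\delta_x,p\Sigma_K]=R+\sum_{u\in U}m_u\big(4h_x(u)-w(u)\big).
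\end{equation}
At every optimal center $x$ one has $p\delta_x=(\delta_x)_+$ on the support of $\Sigma_K$. Also, $p(u)=0$ whenever $m_u>0$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:volume}, $f_K$ is the maximum of the affine functions $1+[\delta_x,p\Sigma_K]$ over all $0\le p\le1$. The set $\Omega(K)$ is defined by the inequalities $4h_x(u)\ge w(u)$, $u\in U$. So (\ref{eq:ell}) is linear programming duality. Replacing $p$ by $(p+1-\check p)/2$ does not change $\ell$, since $\delta_x$ is odd and $\Sigma_K$ is even.

At an optimal center, $R=f_K(x)\ge\ell(x)\ge R$. The first inequality being an equality gives $p\delta_x=(\delta_x)_+$. The second gives $4h_x(u)=w(u)$ when $m_u>0$. In that case $\delta_x(u)<0$, and so $p(u)=0$.
\end{proof}

We fix such a function $p$ and a Minkowski center $z$, and we put $\Lambda=\ell(z)-R$. Since $z\in\Omega(K)$, we have $\Lambda\ge0$.

Suppose that an optimal center is at the origin. We then write $h=h_0$, $\delta=\delta_0$ and $D=\conv(K,-K)$. Off the support of $\Sigma_K$ we set $p$ equal to $1$, $\frac12$ or $0$ according as $\delta$ is positive, zero or negative. Now $p+\check p=1$ and $p\delta=\delta_+$ hold on the whole sphere. Define
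$$
\nu=S(D,K)-pS_0-(1-p)S_1,\qquad \nu'=S(D,-K)-pS_1-(1-p)S_2 .
$$

\begin{lemma}\label{lem:nu}
The measures $\nu$ and $\nu'$ are nonnegative, $\nu$ is concentrated on $\Gamma\cap\{\delta=0\}$, and
\begin{equation}\label{eq:hnu}
[h_z,\nu]=\frac{R+\Lambda}{2}+[2h-3h_z,\,pS_0].
\end{equation}
\end{lemma}

\begin{proof}
If $\delta(u)>0$, then $F(D,u)=F(K,u)$ and $p(u)=1$. If $\delta(u)<0$, then $F(D,u)=F(-K,u)$ and $p(u)=0$. In both cases $\nu$ and $\nu'$ vanish at $u$. If $\delta(u)=0$, then $F(D,u)$ contains both faces, and monotonicity of mixed areas shows that both masses are nonnegative.

Let $b=[h_z,pS_1]$. From (\ref{eq:basic}) and $p+\check p=1$ we get
\begin{equation}\label{eq:wS1}
[w,pS_1]=\tfrac12[w,S_1]=v,
\end{equation}
and therefore
$$
[\delta_z,pS_1]=2b-v,\qquad [\delta_z,pS_2]=-[\delta_z,(1-p)S_0]=v-1+[\delta_z,pS_0].
$$
Hence $R+\Lambda=\ell(z)=2b+2[\delta_z,pS_0]$. On the other hand, $[h_z,S(D,K)]=[h_D,S_0]=v+[\delta,pS_0]$, so that $[h_z,\nu]=b+[\delta-h_z,pS_0]$. Eliminating $b$ and using $\delta-\delta_z=2h-2h_z$ gives (\ref{eq:hnu}).
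\end{proof}

\begin{theorem}\label{th:first}
Let $K$ maximize $\Psi$ on $\PPP_m$, with $|K|=1$, and let $\theta=\theta(K)$. Let $\psi:U\to\RR$ satisfy
$$
0\le\psi\le\tfrac83h_z,\qquad\mbox{and}\qquad \psi\le 4h_z-w\ \mbox{ where } p=0,
$$
and extend it as in Lemma \ref{lem:move}. Then there is an optimal center such that, after a translation which brings it to the origin,
\begin{equation}\label{eq:first}
6[\psi,pS_0]+4[\psi,\nu]\le 3R[\psi,S_0]+4\Lambda+0.16\,\theta .
\end{equation}
\end{theorem}

\begin{proof}
The polytopes $K_\varepsilon$ of Lemma \ref{lem:move} belong to $\PPP_m$. Let $x_\varepsilon$ be an optimal center of $K_\varepsilon$. Along some sequence $\varepsilon\to0+$ these points converge, and by Lemma \ref{lem:attained} their limit is an optimal center of $K$. We take it as the origin, and we estimate $f_{K_\varepsilon}(x_\varepsilon)$ from both sides along this sequence.

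We have
$$
|K_\varepsilon|=1+3\varepsilon[\psi,S_0]+O(\varepsilon^2),\qquad 3[\psi,S_0]\le 8 .
$$
Every tetrahedron containing $K_\varepsilon$ contains $K$, so $\theta(K_\varepsilon)\ge\theta-8\varepsilon+O(\varepsilon^2)$. Thus $\theta(K_\varepsilon)^2\ge\theta^2-16\theta\varepsilon+O(\varepsilon^2)$, and the inequality $\Psi(K_\varepsilon)\le\Psi(K)$ yields
\begin{equation}\label{eq:upper}
f_{K_\varepsilon}(x_\varepsilon)\le R+\varepsilon\big(3R[\psi,S_0]+0.16\,\theta\big)+O(\varepsilon^2).
\end{equation}

The measure $\Sigma_{K_\varepsilon}$ is a quadratic polynomial in $\varepsilon$. Its linear coefficient is the sum of $\tau=2S(K,\psi)+S(-K,\psi)$ and of the reflection of $\tau$. By Lemma \ref{lem:volume}, the relation $p\delta=\delta_+$ and the convergence $x_\varepsilon\to0$,
\begin{align*}
f_{K_\varepsilon}(x_\varepsilon)&\ge|K_\varepsilon|+[\delta_{x_\varepsilon}+\varepsilon(\psi-\check\psi),\,p\Sigma_{K_\varepsilon}]\\
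&=\ell(x_\varepsilon)+\varepsilon\Big(3[\psi,S_0]+[\psi,(2p-1)\Sigma_K]+[|\delta|,\tau]\Big)+o(\varepsilon).
\end{align*}
Since $|\delta|=2h_D-h_K-h_{-K}$, the symmetry of mixed volumes gives
$$
[|\delta|,\tau]=[\psi,\,4S(D,K)+2S(D,-K)-2S_0-3S_1-S_2].
$$
Collecting terms, we find that the coefficient of $\varepsilon$ above is $[\psi,\,6pS_0+4\nu+2\nu']$. As $\psi\ge0$ and $\nu'\ge0$, it is at least the left-hand side of (\ref{eq:first}).

It remains to bound $\ell(x_\varepsilon)$. Let $u\in U$ with $m_u>0$, so that $p(u)=0$. Because $x_\varepsilon\in\Omega(K_\varepsilon)$ and $K_\varepsilon$ is at least as wide as $K$,
$$
4h_{x_\varepsilon}(u)-w(u)\ge-4\varepsilon\psi(u)\ge-4\varepsilon\big(4h_z(u)-w(u)\big).
$$
By (\ref{eq:ell}), this gives $\ell(x_\varepsilon)\ge R-4\varepsilon\Lambda$. Comparison with (\ref{eq:upper}) proves (\ref{eq:first}).
\end{proof}

\noindent{\bf Remark:} The speeds $\psi$ may depend on $p$ and $z$, since both are fixed before the optimal center is selected. The center may not be unique, so the order of these choices matters.

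\section{Maximality in $\RR^3$}\label{sec:max}

\begin{theorem}\label{th:main}
Every convex body $K\subset\RR^3$ has a point $x$ such that $x-K\subset3(K-x)$ and
$$
|\conv(K,2x-K)|\le\Big(3-\frac{\theta(K)^2}{100}\Big)|K| .
$$
In particular $\EE(K)\le3$, with equality if and only if $K$ is a tetrahedron.
\end{theorem}

We have to show that $\Psi\le3$. By Lemma \ref{lem:attained} and the density of polytopes, it suffices to do this on each $\PPP_m$. Assume, to the contrary, that a maximizer $K$ of $\Psi$ on $\PPP_m$ has $\Psi(K)>3$. We normalize $|K|=1$ and keep the notation of Section \ref{sec:prop}. Then $K$ is not a tetrahedron, so
\begin{equation}\label{eq:R}
\theta>0\qquad\mbox{and}\qquad R>3-0.01\,\theta>2.99 .
\end{equation}
The right-hand side of (\ref{eq:crude}) increases with $s$ and is less than $2.85$ for $s=2.1$. Hence $2.1<s\le3$. Put
$$
g=(s+1)h_z,\qquad \alpha=\frac1{2s-3},\qquad \beta=\frac1{s-1}.
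$$
We have $\frac13\le\alpha\le\beta\le1$, and $w\le g\le sw$ by (\ref{eq:mink}).

Call a normal $u\in U$ {\it marked} if $p(u)=1$. Call an edge $e$ {\it marked} if at least one endpoint of $\Gamma_e$ is marked. On $U$ we define
$$
\omega=\begin{cases}\alpha g&\mbox{at marked normals},\\ \max(w,\beta g)&\mbox{at unmarked normals},\end{cases}
\qquad\qquad \psi=g-\omega .
$$
Then $g/3\le\omega\le g$, so $0\le\psi\le\frac83h_z$. Where $p=0$ we have $\psi\le g-w\le4h_z-w$. Thus Theorem \ref{th:first} applies, and we place the origin at the center which it provides. We extend $\omega$ to $\Gamma$ as $g-\psi$; this extension is linear on each $\Gamma_e$. Note that $\delta\ge0$ at marked normals and $\delta\le0$ at unmarked ones.

We also set
$$
\varphi=\alpha g+2(1-\alpha)h,\qquad c=(s+1)\alpha+2(1-\alpha),
$$
so that $\varphi-ch$ is a linear function. Let $\gamma:\Gamma\to\RR$ be equal to $\varphi$ at marked normals and in the interior of the arcs of marked edges, and equal to $\omega$ elsewhere.

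The proof needs two estimates. The first one, which is carried out edge by edge, reduces the integral of $\omega$ against $\nu$ to a sum over the facets.

\begin{lemma}\label{lem:edgeest}
One has $[\omega,\nu]\le 2v+[c\delta-\gamma,\,pS_0]$.
\end{lemma}

\begin{proof}
We begin with pointwise bounds. Let $u=c_1u_1+c_2u_2\in\Gamma_e$, where $u_1,u_2$ are the endpoints and $c_1,c_2\ge0$. For $q\in K$ we have $h_q(u)=c_1h_q(u_1)+c_2h_q(u_2)$, and both terms are nonnegative. Taking the maximum over $q$ gives
\begin{equation}\label{eq:width}
c_iw(u_i)\le w(u),\qquad i=1,2 .
\end{equation}

At an unmarked normal, $\omega\le\beta g+(1-\beta)w\le2w$. Suppose that $e$ is unmarked. If $\omega=w$ at both endpoints, then (\ref{eq:width}) gives $\omega\le2w$ on $\Gamma_e$. Otherwise $\omega=\beta g$ at one endpoint. Then the linearity of $g$ and $\omega$ on $\Gamma_e$, together with (\ref{eq:width}) for the other endpoint, gives
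$$
\omega\le\beta g+(1-\beta)w\le\big(1+\beta(s-1)\big)w=2w\quad\mbox{on }\Gamma_e .
$$
Since $0\in\Omega(K)$, we have $h\le\frac34w$, and so $\varphi\le\big(\alpha s+\frac32(1-\alpha)\big)w=2w$. Therefore
\begin{equation}\label{eq:g1}
\gamma\le2w\quad\mbox{on }\Gamma .
\end{equation}

Next, $\omega\le\alpha g+(1-\alpha)w$ at every point of $U$. This is clear when $\omega$ equals $\alpha g$ or $w$. When $\omega=\beta g$, it follows from $g\le sw$ and
$$
(\beta-\alpha)s=\frac{s(s-2)}{(s-1)(2s-3)}\le\frac{2(s-2)}{2s-3}=1-\alpha .
$$
If $e$ is marked, then $\omega=\alpha g$ at one endpoint, and (\ref{eq:width}) gives $\omega\le\alpha g+(1-\alpha)w$ on all of $\Gamma_e$. Where $\delta=0$ we have $w=2h$, so the last expression equals $\varphi$. Thus $\omega\le\varphi$ on $\Gamma_e\cap\{\delta=0\}$ for every marked edge $e$. In particular
\begin{equation}\label{eq:g2}
\omega\le\gamma\quad\mbox{on }\Gamma\cap\{\delta=0\}.
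\end{equation}

Now apply Lemma \ref{lem:edges} to $\delta_+=h_D-h_{-K}$. It gives a decomposition
$$
\sum_e\sigma_e=S(K,\delta_+)=\nu+pS_0-pS_1 .
$$
If $e$ is unmarked, then $\delta_+$ vanishes at both endpoints of $\Gamma_e$ and $\gamma-\varphi$ is linear on $\Gamma_e$. So $[\gamma-\varphi,\sigma_e]=0$.

If $e$ is marked, then $\gamma-\varphi$ vanishes on $\Gamma_e$ except possibly at an unmarked endpoint $u$. If $\delta(u)<0$, then $\sigma_e(\{u\})=0$. If $\delta(u)=0$, then $\sigma_e(\{u\})\ge0$ and $\gamma(u)=\omega(u)\le\varphi(u)$. So $[\gamma-\varphi,\sigma_e]\le0$.

Summing over the edges, we obtain
$$
[\gamma,\,\nu+pS_0-pS_1]\le[\varphi,S(K,\delta_+)]=c\,V(K,\delta_+,K)=c\,[\delta,pS_0].
$$
Finally, $[\omega,\nu]\le[\gamma,\nu]$ by (\ref{eq:g2}) and Lemma \ref{lem:nu}, while $[\gamma,pS_1]\le2v$ by (\ref{eq:g1}) and (\ref{eq:wS1}).
\end{proof}

The second estimate will show that each facet contributes with the right sign.

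\begin{lemma}\label{lem:facetest}
At every point of $U$,
$$
Q:=9(w-\omega)+p\,\big(6g+6\omega-8(s+1)h+4c\delta-4\gamma\big)\le0 .
$$
\end{lemma}

\begin{proof}
Fix $u\in U$ and divide all the quantities by $w(u)$. We may then write $w=1$, $h=(1+\delta)/2$ and $1\le g\le s$. If $s\ge2.65$, then (\ref{eq:close}) with $x=0$ gives
\begin{equation}\label{eq:gsmall}
g\le(s+1)h+\frac{(s+1)(3-s)}{4(s-2)}\le\frac{s+2}{2}+\frac{s+1}{2}\,\delta .
\end{equation}
Indeed, the middle fraction decreases with $s$ and is less than $\frac12$ at $s=2.65$.

{\it Case $p=0$.} Here $\omega\ge1$, so $Q\le0$.

{\it Case $0<p<1$.} Here $\delta=0$ and $\gamma=\omega\ge\max(1,\beta g)$. So $Q$ lies between $9(1-\omega)\le0$ and
$$
5-4s+6g-7\omega\le 5-4s+(6-7\beta)g=:Q_1(g).
$$
The function $Q_1$ is affine and $Q_1(0)<0$. If $s\le2.65$, then
$$
Q_1(s)=\frac{2s^2-4s-5}{s-1}<0,
$$
so $Q_1(g)<0$. If $s\ge2.65$, then $g\le(s+2)/2$ by (\ref{eq:gsmall}), and
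$$
Q_1\Big(\frac{s+2}{2}\Big)=\frac{15}{2}-s-\frac{21}{2(s-1)}\le-\frac34 ,
$$
because the middle expression is increasing on $(2,3]$. Again $Q_1(g)<0$.

{\it Case $p=1$.} Here $\delta\ge0$, $\omega=\alpha g$ and $\gamma=\varphi$. Substitution gives
$$
Q=Q_2(g)-4s(1-\alpha)\delta,\qquad\mbox{where}\quad Q_2(g)=1-4s+4\alpha+(6-7\alpha)g .
$$
We have $Q_2(0)<0$. If $s\le2.65$, then
$$
Q_2(s)=\frac{4s^2-11s+1}{2s-3}<0,
$$
since the numerator is convex and equals $-5$ at $2$ and $-0.06$ at $2.65$. Thus $Q<0$. If $s\ge2.65$, then $6-7\alpha>0$, and (\ref{eq:gsmall}) yields
$$
Q\le\Big(\frac{21}{4}-s-\frac{33}{4(2s-3)}\Big)+\frac{2(3-s)-(7-s)\alpha}{2}\,\delta .
$$
The first term is increasing on $(2,3]$ and equals $-\frac12$ at $s=3$. The coefficient of $\delta$ is at most $\frac12\big(0.7-\frac43\big)<0$. So $Q<0$ in this case too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Insert $\psi=(s+1)h_z-\omega$ in (\ref{eq:first}). Evaluate $[h_z,\nu]$ by (\ref{eq:hnu}), and bound $[\omega,\nu]$ by Lemma \ref{lem:edgeest}. With $C=3[\omega,S_0]-(s+1)$, the result is
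$$
RC+2(s-1)\Lambda\le 8v+\big[6g+6\omega-8(s+1)h+4c\delta-4\gamma,\ pS_0\big]+0.16\,\theta .
$$
We may drop the term containing $\Lambda\ge0$. By Lemma \ref{lem:facetest} it follows that
$$
RC\le 8v-9[w-\omega,S_0]+0.16\,\theta .
$$
Since $g/3\le\omega\le g$ and $[g,S_0]=s+1\le4$, we have $0\le C\le8$. Hence (\ref{eq:R}) gives $RC\ge3C-0.08\,\theta$. Also $[w,S_0]=1+v$, so that
$$
3C=9v+6-3s-9[w-\omega,S_0].
$$
Combining these three relations, we get
$$
v-3(s-2)\le0.24\,\theta .
$$
On the other hand, Proposition \ref{prop:asym} provides a tetrahedron $\Delta\supset K$ with
$$
v-3(s-2)\ge3(s-2)\big(|\Delta|-1\big)\ge0.3\,\theta ,
$$
because $s>2.1$ and $|\Delta|-1\ge1-1/|\Delta|\ge\theta$. This contradicts $\theta>0$.

Therefore $\Psi\le3$ for all convex bodies in $\RR^3$, which is the first assertion. If $K$ is not a tetrahedron, then $\theta(K)>0$ and $\EE(K)\le\Phi(K)<3$. For tetrahedra we have seen that $\EE=3$.
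\end{proof}

\noindent{\bf Remark:} The proof does not show that $x$ can be taken to be the centroid of $K$, and it leaves (\ref{eq:FR}) open for $n\ge4$. The dimension is used in an essential way: in $\RR^3$ the middle mixed volume of $K$ and $-K$ is $v=V(K,K,-K)$, which is a sum over the facets of $K$ and can thus be compared with the speeds at which these facets move.

\end{document}
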